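# Many minimal surfaces bounded by a curve of total curvature less than 4π

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ekholm, White and Wienholtz conjectured that a smooth Jordan curve of total curvature at most $4\pi$ bounds one minimal disc, at most two minimal Möbius strips, and no other minimal surfaces. We disprove this in $\mathbb R^3$. For each $N$ we construct curves of total curvature less than $4\pi-c/N$ that bound at least $\binom Nk$ stable embedded minimal surfaces of nonorientable genus $k$, for every $1\le k\le N$. Even the least-area surface bounded by such a curve has genus at least $N$.

## 1. Introduction

Write $\operatorname{tc}(\Gamma)$ for the total curvature of a curve $\Gamma$. A *minimal surface bounded by* $\Gamma$ is a possibly branched conformal harmonic map of a compact surface, continuous up to the boundary, that takes the boundary homeomorphically onto $\Gamma$. A connected nonorientable surface with one boundary component has *genus* $k$ if its Euler characteristic is $1-k$. Genus one is the Möbius strip.

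### Previous results

Nitsche [N] proved that an analytic Jordan curve in $\mathbb R^3$ with $\operatorname{tc}\le4\pi$ bounds exactly one minimal disc. Meeks and Yau [MY] showed that it bounds no other minimal surface if it also lies on the boundary of a convex set.

Ekholm, White and Wienholtz [EWW] proved that every minimal surface bounded by a smooth Jordan curve with $\operatorname{tc}\le 4\pi$ is smoothly embedded. They found such a curve bounding two minimal Möbius strips, and made the following conjecture.

> **Conjecture** [EWW, §5]. In addition to a unique minimal disc, a smooth Jordan curve with $\operatorname{tc}\le4\pi$ bounds at most two minimal Möbius strips and no other minimal surfaces.

They also asked for the infimum $\kappa_k$ of the total boundary curvature of nonorientable minimal surfaces of genus $k$. They noted that the conjecture would give $\kappa_k=4\pi$ for $k\ge2$.

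Later, Tinaglia [T] bounded the genus of orientable minimal surfaces with $\operatorname{tc}<4\pi$ in terms of the geometry of the curve. White [W2] proved that a minimal surface other than a disc requires $\operatorname{tc}>3\pi$, and $\operatorname{tc}>(2\pi)^{3/2}e^{-1/2}$ if it is orientable. Many solutions, and solutions of large genus, were known for curves slightly *above* $4\pi$ [B, AT]. Below $4\pi$, the best example known to me is that of [EWW].

### New results

**Theorem.** There is a constant $c>0$ with the following property. For every $N\ge1$ there is a nonempty $C^2$-open set $\mathcal U_N$ of smooth Jordan curves in $\mathbb R^3$ such that every $\Gamma\in\mathcal U_N$ satisfies
$$\operatorname{tc}(\Gamma)<4\pi-\frac cN,$$
and the following hold.

**(a)** For each $1\le k\le N$, every $\Gamma\in\mathcal U_N$ bounds at least $\binom Nk$ distinct stable embedded nonorientable minimal surfaces of genus $k$.

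**(b)** Every area-minimizing flat chain mod 2 bounded by a curve in $\mathcal U_N$ is a smooth nonorientable surface of genus at least $N$.

**(c)** Every curve in a dense subset of $\mathcal U_N$ also bounds at least $\binom Nk$ unstable embedded nonorientable minimal surfaces of genus $k$, for each $1\le k\le N$.

Being open, $\mathcal U_N$ contains real-analytic curves. The conjecture therefore fails both for the number of Möbius strips and for the possible topological types. Taking $N=k$ gives
$$\kappa_k\le4\pi-c/k<4\pi\qquad\text{for every }k.$$
The theorem does not decide the separate conjecture that the disc is the only *orientable* solution.

### Method

Our reduced functional resembles, and part (c) is motivated by, the scheme used by Kim [K], following Struwe, for minimal annuli. There a surface is replaced by boundary data in a convex set, and one studies the energy of the optimal extension. An energy barrier controls the change of topological type, and a relative minimizer forces an unstable solution.

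Here the data are arcs that cut the desired surface into discs. The curve has four nearly parallel strands, which can be joined in pairs by ribbons in two ways of almost equal area. Each switch between the two pairings lowers the Euler characteristic by one. Slightly bending the strands creates energy barriers that trap the switches. This resembles the pinning of transition layers in [AMP].

## 2. Results used

**(F1) Plateau's problem** (Douglas, Radó, Hildebrandt; see [DHS]). A rectifiable Jordan curve $J$ bounds a minimal disc of least area. It is smooth up to every open smooth arc of $J$. Admissible competitors include discs obtained by gluing finitely many Lipschitz or minimal pieces along rectifiable arcs, and their deformations.

**(F2) Allard's interior and boundary regularity** [A]. Let $V_n$ be integral 2-varifolds in an open set, stationary away from smooth curves $\Gamma_n\subset\operatorname{spt}V_n$. Suppose that $\Gamma_n$ converges in $C^2$ to the two edges of a flat strip $\Sigma$, and that the area measures converge to $\mathcal H^2|_\Sigma$. Then on compact subsets, for large $n$, $V_n$ is a smooth multiplicity-one surface with boundary $\Gamma_n$. These surfaces converge to $\Sigma$ in $C^1$ up to the boundary.

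**(F3) Embeddedness** [EWW, Theorem 3.2]. A minimal surface bounded by a smooth Jordan curve with $\operatorname{tc}\le4\pi$ is a smooth embedded manifold with boundary.

**(F4) Degree theory** ([EWW, §11], [W1]). For a dense set of smooth Jordan curves with $\operatorname{tc}<4\pi$, the minimal surfaces of each topological type are finite in number and have nullity zero. For each type other than the disc, $\sum(-1)^{\operatorname{index}}=0$. Indeed, this sum is invariant under deformation within the class, and every curve in the class can be deformed within it to a circle. See also [W2] for the compactness and deformation theorems.

We use (F4) only for part (c).

## 3. The curves

Fix a smooth function $\Psi$, compactly supported in $(5/4,7/4)$, with $\max\Psi=1$ and $\min\Psi=-1$. Put
$$K=\int|\Psi'''|,\qquad \eta=\frac1{10KN},\qquad \varepsilon=c_0\eta,\qquad T=2^{N+1}.$$
Constants denoted by $C$, or implicit in $O(\cdot)$, depend only on $\Psi$. The small constant $c_0>0$ is chosen last, independently of $N$. In particular we assume $\varepsilon\le1/100$.

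For $0\le t\le T$ define
$$\varphi(t)=\eta\sum_{m=0}^{N-1}2^m\Psi'(2^{-m}t).$$
Then $\int|\varphi''|=1/10$, so $|\varphi'|\le1/10$ and $|\varphi|\le t/10$. Also $t|\varphi''|\le C$.

We call the intervals $[\rho,2\rho]$, with $\rho=2^m$ and $0\le m<N$, *cells*. On a cell,
$$\int_\rho^s\varphi=-\int_s^{2\rho}\varphi=\eta\rho^2\Psi(s/\rho).\tag{1}$$

Let $a=t+\varphi$ and $b=t-\varphi$. Consider the four strands $t\mapsto(p_i^0(t),t)$, where
$$p_1^0=\varepsilon(a,b),\quad p_2^0=\varepsilon(-a,b),\quad p_3^0=\varepsilon(-a,-b),\quad p_4^0=\varepsilon(a,-b).$$
The third coordinate is the height $z$. The three pairings of the strands are
$$A=\{12,34\},\qquad B=\{23,41\},\qquad D=\{13,24\}.$$

Form a closed curve as follows. Start at the origin, go up strand 1, cross horizontally to strand 2, and descend to the origin. Then go up strand 4, cross horizontally to strand 3, and descend. Thus strands 1 and 4 ascend, while strands 2 and 3 descend.

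The total curvature has three contributions.

- Each of the two corners at the origin has exterior angle $\pi-2\arctan(\sqrt2\varepsilon)$.
- Each of the four top corners has exterior angle $\frac\pi2+\arcsin\bigl(\varepsilon/\sqrt{1+2\varepsilon^2}\bigr)\le\frac\pi2+\varepsilon$.
- Each strand has total curvature at most $\int|(p_i^0)''|=\sqrt2\varepsilon/10$.

Their sum is at most
$$4\pi-4\arctan(\sqrt2\varepsilon)+4\varepsilon+\tfrac25\sqrt2\,\varepsilon<4\pi-\varepsilon,$$
where we used $\arctan x\ge x-x^3/3$.

The curve is straight on both sides of each corner. Round each corner by a small smooth convex arc in its own plane, away from the heights in
$$I=[\varepsilon,(1-\varepsilon)T].$$
This preserves total curvature. The two bottom corners lie in the planes $x=y$ and $x=-y$. Round them so that they cross the $z$-axis at different positive heights. The result is a smooth Jordan curve.

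Let $\mathcal U_N$ be a sufficiently small $C^2$-neighbourhood of this curve. For small $c_0$, every $\Gamma\in\mathcal U_N$ has these properties:

1. $\operatorname{tc}(\Gamma)<4\pi-\varepsilon$, and $\Gamma$ lies in the convex cone $|(x,y)|<2\varepsilon z$.
2. Over $I$, the curve consists of four strands $(p_i(t),t)$ with
$$|p_i-p_i^0|\le\varepsilon^2t,\qquad |p_i'|\le2\varepsilon,\qquad t|p_i''|\le1.$$
3. Below $I$, two arcs of length at most $C\varepsilon$ join the strands according to $D$. Above $I$, two arcs of length at most $C\varepsilon T$ join them according to $A$.

This gives the curvature bound in the Theorem, with $c=c_0/(10K)$. Fix $\Gamma\in\mathcal U_N$ from now on.

For a pairing $P$, let $L_P(t)=\sum_{ij\in P}|p_i(t)-p_j(t)|$. Then
$$|L_A-4\varepsilon(t+\varphi)|\le4\varepsilon^2t,\qquad |L_B-4\varepsilon(t-\varphi)|\le4\varepsilon^2t,\qquad L_D\ge5\varepsilon t.\tag{2}$$
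In particular $L_D\ge\max(L_A,L_B)$. Each chord $[p_i(t),p_j(t)]$ with $ij\in A\cup B$ has length between $1.7\varepsilon t$ and $2.3\varepsilon t$.

The *ruled strip* swept out by such chords over an interval $W\subset I$ has area at most
$$(1+2\varepsilon^2)\int_W|p_i-p_j|\,dt.\tag{3}$$

## 4. Ribbons of small excess

Let $ij\in A\cup B$. A *$\theta$-arc* of type $ij$ at height $t$ is a graph in the plane $z=t$, over the chord $[p_i(t),p_j(t)]$, of a $\theta$-Lipschitz function vanishing at the endpoints. If the chord has length $\ell$, the arc stays within $\theta\ell/2$ of it. The planar *sliver* between arc and chord has area at most $\theta\ell^2/4$.

An *$ij$-ribbon* over an open interval $W\subset I$ is a proper continuous map $u$ from a surface with boundary to the slab $\{z\in W\}$ such that:

- $u$ is a branched minimal immersion in the interior;
- $u$ maps the boundary homeomorphically onto strands $i$ and $j$ over $W$;
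- $u$ is smooth up to the boundary, except possibly at finitely many points.

Its *excess* is
$$e(u)=\operatorname{area}(u)-\int_W|p_i-p_j|\,dt.$$
Almost every level set of the height contains an arc joining the two strands. Hence $e(u)\ge0$ by the coarea formula. The same holds over each subinterval of $W$, and the excesses over disjoint subintervals sum to at most $e(u)$.

**Lemma 1.** For each $0<\theta\le1/4$ there is $\delta(\theta)>0$, depending only on $\theta$, with the following property. Let $r=2^m$ with $0\le m\le N$, let $|t-r|\le r/10$, and suppose $\varepsilon\le\delta(\theta)$. Let $u$ be an $ij$-ribbon over $(t-\varepsilon r,t+\varepsilon r)$ with
$$e(u)\le\delta(\theta)\varepsilon^2r^2.$$
Then near height $t$ the ribbon is a smooth embedded surface with boundary, and it meets the plane $z=t$ transversally in a single $\theta$-arc.

*Proof.* Otherwise take counterexamples with $\varepsilon\to0$ and $e(u)/(\varepsilon r)^2\to0$. Translate $(p_i(t),t)$ to the origin and dilate by $1/(\varepsilon r)$.

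The new strands are graphs over $(-1,1)$ whose first and second derivatives are at most $2\varepsilon$. Their distance at height zero lies in $[1,3]$. Along a subsequence they converge in $C^2$ to the edges of a vertical flat strip $\Sigma$. The total masses of the area measures $\mu_n$ of the ribbons, counted with multiplicity, tend to $\operatorname{area}(\Sigma)$.

The length of a level set, minus the length of the corresponding chord, is nonnegative. It tends to zero in $L^1(-1,1)$ by the coarea formula, and hence almost everywhere along a further subsequence. At almost every height, the level arcs joining the strands therefore converge to the chord of $\Sigma$.

By the coarea formula and Fatou's lemma, every weak limit of $\mu_n$ dominates $\mathcal H^2|_\Sigma$. Comparing total masses gives $\mu_n\to\mathcal H^2|_\Sigma$, with no loss of mass.

The monotonicity formula now confines the ribbons, in $|z|\le3/4$, to arbitrarily small neighbourhoods of $\Sigma$. By (F2) they converge to $\Sigma$ in $C^1$ in $|z|\le1/2$, up to the boundary and with multiplicity one. Multiplicity one excludes branch points and multiple points. So the conclusion holds for large $n$, a contradiction. ∎

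Fix the absolute constants
$$\delta_1=\delta(1/4),\qquad \theta_0=\min\{1/4,\delta_1/20\},\qquad \delta_0=\min\{\delta(\theta_0),\delta_1/2\}.$$
We require $c_0$ to be so small that $\varepsilon\le\delta_0/4$.

## 5. The reduced functional

Fix a word
$$w=(w_0,\dots,w_N)\in\{A,B\}^{N+1},\qquad w_N=A.$$
Let $k$ be the number of indices $m$ with $w_m\ne w_{m+1}$. There are exactly $\binom Nk$ words with a given $k$.

A *configuration* consists of a $\frac12$-arc of type $ij$ at height $2^m$, for every $0\le m\le N$ and every $ij\in w_m$. We call these $2N+2$ arcs *cross arcs*. The two cross arcs at a height $t$ are disjoint, since each stays within $0.6\varepsilon t$ of its chord and the chords are at least $1.7\varepsilon t$ apart. In the uniform topology on the graphing functions, the configurations form a compact convex set $\mathcal C_w$.

The cross arcs and the pieces of $\Gamma$ between them form the following Jordan curves:

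- one *bottom curve*, in $z\le1$;
- one *transition curve* in each cell with $w_m\ne w_{m+1}$;
- two *ribbon curves* in each cell with $w_m=w_{m+1}$;
- two *top curves*, in $z\ge2^N$.

There are $2N-k+3$ curves, and each cross arc belongs to two of them. Fill each curve with an abstract disc and glue the discs along the cross arcs. This gives a connected surface $S_w$ with one boundary component and
$$\chi(S_w)=(2N-k+3)-(2N+2)=1-k.\tag{4}$$

For $\mathbf a\in\mathcal C_w$, let $\mathcal E(\mathbf a)$ be the sum of the least areas of discs spanning these curves. Changing a cross arc changes each adjacent least area by at most the planar area between the old and new arcs. Hence $\mathcal E$ is continuous and attains its minimum on $\mathcal C_w$.

The next lemma is the barrier estimate. It keeps the changes of pairing away from the cross arcs.

**Lemma 2.** For $c_0$ sufficiently small the following holds. Let $u$ be a least-area disc spanning one of the curves of a configuration. Let $\alpha$ be a cross arc of that curve, of type $ij$ and at height $r$. Then, between the heights $r$ and $r\pm r/8$ on the side where $u$ lies, the part of $u$ adjacent to $\alpha$ is an $ij$-ribbon of excess at most $C\varepsilon^2r^2$.

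*Proof.* **Ribbon and top curves.** For a ribbon curve, compare $u$ with the ruled strip and two slivers. For a top curve, use one sliver and the ruled strip up to height $(1-\varepsilon)T$. Fill the remaining loop, which has length at most $C\varepsilon T$, by a cone. In both cases (3) gives the claim.

**Transition curves.** Let the cell be $[\rho,2\rho]$, with lower pairing $P$ and upper pairing $Q$. Call a height *regular* if it is a regular value of $z\circ u$ and of its boundary restriction. Almost every height in the cell is regular.

A regular level set has no closed component, because $z\circ u$ is a nonconstant harmonic function on a disc. It therefore consists of two disjoint arcs. By the cyclic order of their endpoints on the boundary circle, their pairing is $P$ or $Q$.

Suppose the pairing at height $t$ is $Q$. The two level arcs cut off two subdiscs containing the upper cross arcs, and $z\le t$ on the remainder by the maximum principle. So every higher regular level also has pairing $Q$.

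Thus there is $s\in[\rho,2\rho]$ such that the pairing is $P$ below $s$ and $Q$ above $s$. The same separation argument shows that $u$ consists of two ribbons over $(\rho,s)$ and of two ribbons over $(s,2\rho)$. Their excesses sum to $\operatorname{area}(u)-G(s)$, where
$$G(s)=\int_\rho^sL_P+\int_s^{2\rho}L_Q.$$
By (1) and (2),
$$G(s)=6\varepsilon\rho^2\pm8\varepsilon\eta\rho^2\Psi(s/\rho)+O(\varepsilon^2\rho^2),\tag{5}$$
with the plus sign when $P=A$.

For any $s'\in(\rho,2\rho)$ we form a competitor. Take the two ruled strips of pairing $P$ below $s'$, the horizontal quadrilateral with vertices $p_1(s'),\dots,p_4(s')$, and the two ruled strips of pairing $Q$ above $s'$. Add the four slivers at the cross arcs. This is a disc spanning the transition curve. The quadrilateral and slivers have area $O(\varepsilon^2\rho^2)$, so (3) yields
$$G(s)\le\operatorname{area}(u)\le\min G+C\varepsilon^2\rho^2.$$
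The total excess is therefore at most $C\varepsilon^2\rho^2$. Moreover, (5) gives
$$\pm\Psi(s/\rho)\le-1+C\varepsilon/\eta=-1+Cc_0<0.$$
Hence $5\rho/4<s<7\rho/4$. This proves the claim for both $r=\rho$ and $r=2\rho$.

**The bottom curve.** As before, there is $s\in[\varepsilon,1]$ such that the pairing is $D$ on $(\varepsilon,s)$ and $w_0$ on $(s,1)$. As a competitor, take the two ruled strips of pairing $w_0$ over $[\varepsilon,1]$, two slivers, and a cone over the remaining loop. That loop has length at most $C\varepsilon$. Hence
$$\int_\varepsilon^sL_D+\int_s^1L_{w_0}\le\operatorname{area}(u)\le\int_\varepsilon^1L_{w_0}+C\varepsilon^2.$$
For $t\le1$, (2) gives $L_D-L_{w_0}\ge\varepsilon t/2$. It follows that $s^2\le C\varepsilon$, so $s\le1/2$. The same inequalities bound the excess of the two ribbons over $(s,1)$ by $C\varepsilon^2$. ∎

## 6. Proof of part (a)

Let $\mathbf a$ minimize $\mathcal E$ on $\mathcal C_w$, and span each of its curves by a least-area disc. We modify the resulting map of $S_w$ near each cross arc and show that the outcome is a minimal surface.

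**Step 1: nearly straight arcs on both sides of a cross arc.** Let $\alpha$ be a cross arc of type $ij$ at height $r$. Each of the intervals $(0.9r,0.95r)$ and $(1.05r,1.1r)$ contains at least $1/(80\varepsilon)$ disjoint open intervals of length $2\varepsilon r$.

By Lemma 2, on each side of $\alpha$ the adjacent ribbon has excess at most $C\varepsilon^3r^2$ over one of these intervals. For small $c_0$ this is at most $\delta_0\varepsilon^2r^2$. Let $t^-<r<t^+$ be the midpoints of the two chosen intervals.

Lemma 1 gives smooth $\theta_0$-arcs $\beta^\pm$ at heights $t^\pm$ in the two adjacent discs. Each $\beta^\pm$ cuts off from its disc a *collar*, namely the subdisc between $\beta^\pm$ and $\alpha$. Collars belonging to different cross arcs are disjoint in $S_w$.

**Step 2: replacement.** The two collars at $\alpha$ together form a disc. Its boundary is the Jordan curve made of $\beta^-$, $\beta^+$ and the two intervening pieces of the strands. Replace this disc by a least-area disc $R_\alpha$ with the same boundary.

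By the maximum principle, $R_\alpha$ is an $ij$-ribbon over $(t^-,t^+)$. The chords there have length at most $3\varepsilon r$. Comparison with the ruled strip and two slivers gives
$$e(R_\alpha)\le 2\cdot\frac{\theta_0(3\varepsilon r)^2}{4}+2\varepsilon^2\cdot3\varepsilon r\cdot\frac r5\le(5\theta_0+2\varepsilon)\varepsilon^2r^2\le\frac{\delta_1}2\varepsilon^2r^2.\tag{6}$$
By Lemma 1, $R_\alpha$ meets the plane $z=r$ transversally in a single $\frac14$-arc $\alpha'$.

Make this replacement at every cross arc. We obtain a map $X$ of $S_w$ and a configuration $\mathbf a'\in\mathcal C_w$ formed by the arcs $\alpha'$. These arcs cut $X$ into discs spanning the curves of $\mathbf a'$. Since replacement does not increase area,
$$\mathcal E(\mathbf a')\le\operatorname{area}(X)\le\mathcal E(\mathbf a)=\min_{\mathcal C_w}\mathcal E.\tag{7}$$
Equality must hold throughout. In particular, no deformation of $X$ that fixes $\Gamma$ and the arcs $\alpha'$ can decrease area.

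**Step 3: smoothness at the seams.** The only seams of $X$ are the arcs $\beta^\pm$. Let $\beta$ be one of them, at height $t$.

The old disc is smoothly immersed along $\beta$ by Step 1. The new disc $R_\alpha$ is smooth up to the open arc $\beta$ by (F1). It is immersed there by the Hopf lemma, because its height attains an extremum along $\beta$. The two sheets lie on opposite sides of the plane $z=t$.

Let $\nu_1,\nu_2$ be their outward unit conormals. A variation field $V$ supported near an interior point of $\beta$ has first variation $\int_\beta(\nu_1+\nu_2)\cdot V$. This vanishes by (7), so $\nu_1=-\nu_2$. The two sheets thus form locally a $C^1$ graph that solves the minimal surface equation weakly. Such a graph is smooth.

Consequently the two sheets together form an $ij$-ribbon over $(t-\varepsilon r,t+\varepsilon r)$, with the endpoints of $\beta$ as the only possible exceptional boundary points. By Step 1 and (6), its excess is at most $\delta_1\varepsilon^2r^2$. Lemma 1 shows that it is smooth at those endpoints too.

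Give $S_w$ the induced conformal structure near the seams, and the conformal structures of the discs elsewhere. Then $X$ is a minimal surface bounded by $\Gamma$. By (F3) it is a smooth embedding. Denote its image by $M_w$.

**Step 4: stability.** The surface $M_w$ is transverse to the horizontal planes along the arcs $\alpha'$, and these are $\frac14$-arcs. After any sufficiently $C^1$-small deformation fixing $\Gamma$, the corresponding level arcs are still $\frac12$-arcs. They cut the deformed surface into discs spanning the curves of a configuration in $\mathcal C_w$. Its area is therefore at least $\min\mathcal E=\operatorname{area}(M_w)$. So $M_w$ is a local minimizer of area, and in particular is stable.

**Step 5: topology and counting.** By (4), $\chi(M_w)=1-k$.

On an oriented surface, a regular level arc of the height joins an ascending point of the oriented boundary to a descending point. A level arc of type 41 joins two ascending strands of $\Gamma$. Thus:

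$(*)$ *A surface bounded by $\Gamma$ that has a regular level arc of type 41 is nonorientable.*

If $k\ge1$, the word $w$ contains $B$. Hence $M_w$ is nonorientable of genus $k$.

Finally, the component of $M_w\cap\{z=2^m\}$ that starts on strand 1 ends on strand 2 if $w_m=A$, and on strand 4 if $w_m=B$. So $M_w$ determines $w$. The $\binom Nk$ words with $k$ changes therefore give distinct surfaces. ∎

## 7. Proof of parts (b) and (c)

**Part (b).** Let $M$ be an area-minimizing flat chain mod 2 with boundary $\Gamma$. It is smooth and embedded in the interior [F].

At a boundary point, a tangent cone is a union of an odd number of half-planes with a common edge. Among three or more such half-planes, two would meet at an angle less than $\pi$, and cutting that corner would reduce area. So the cone is a single half-plane, and $M$ is smooth at the boundary by [A].

The surface $M$ is connected, since $\mathbb R^3$ contains no closed minimal surface. By the convex hull property it lies in the cone $|(x,y)|<2\varepsilon z$. Each regular level in $I$ consists of two arcs and possibly some closed curves, and so determines a pairing.

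*Claim: both $A$ and $B$ occur at regular levels in every cell.*

In the cell $[\rho,2\rho]$ choose regular heights $t_1\in(\rho,5\rho/4)$ and $t_2\in(7\rho/4,2\rho)$. Suppose one of $A,B$ does not occur between them. We have $L_D\ge\max(L_A,L_B)$ and $\int_{t_1}^{t_2}\varphi=0$, so the coarea formula and (2) give
$$\operatorname{area}(M\cap\{t_1<z<t_2\})\ge\int_{t_1}^{t_2}4\varepsilon t\,dt-C\varepsilon^2\rho^2.$$

Choose $s$ with $\Psi(s/\rho)=-1$. Replace this part of $M$ by the ruled strips of pairing $A$ over $[t_1,s]$, the horizontal quadrilateral at height $s$, and the ruled strips of pairing $B$ over $[s,t_2]$.

At each of the heights $t_1,t_2$, the old slice and the new chords form a mod 2 cycle in a horizontal disc of radius $4\varepsilon\rho$. This cycle bounds a subset of that disc. Adding these two subsets restores the boundary $\Gamma$. The total area inserted is at most
$$\int_{t_1}^{t_2}4\varepsilon t\,dt-8\varepsilon\eta\rho^2+C\varepsilon^2\rho^2.$$
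For small $c_0=\varepsilon/\eta$ this contradicts minimality, and the claim follows.

By $(*)$, $M$ is nonorientable. Choose one level with pairing $A$ and one with pairing $B$ in each cell. List the pairings of these $n=2N$ levels in order of height as $P_1,\dots,P_n$. The sequence
$$D,P_1,\dots,P_n,A$$
has $q\ge N+1$ changes.

Cut $M$ along the $2n$ level arcs to obtain a surface $M'$ with $\chi(M')=\chi(M)+2n$. Each consecutive pair in the sequence contributes one boundary circle to $M'$ if the two pairings differ, and two if they agree. Every component of $M'$ has boundary, and so has Euler characteristic at most one. Therefore
$$\chi(M)+2n\le2(n+1)-q.$$
The genus of $M$ is thus $1-\chi(M)\ge q-1\ge N$. ∎

**Part (c).** Take $\Gamma\in\mathcal U_N$ in the dense set of (F4). By (a), it bounds at least $\binom Nk$ nonorientable minimal surfaces of genus $k$ and index zero. The signed count for this topological type vanishes, so at least $\binom Nk$ surfaces of this type have odd index. They are unstable, and they are embedded by (F3). ∎
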